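# Approximate Pure Equilibria in Network Design Games with Fair Cost Sharing: Polynomial Inapproximability and Membership in PPAD∩PLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study network design games with fair cost sharing: each player chooses a path in a directed graph, and the cost of an edge is split equally among its users. Exact pure Nash equilibria of these games are PLS-complete to compute. An approximation factor linear in the number of players is easy to achieve, and it has been open whether an efficient algorithm can achieve a constant or logarithmic factor. We prove that, for some constant $\delta>0$, computing an $n^\delta$-approximate pure Nash equilibrium of a game of size $n$ is UEOPL-hard. Hence, under standard cryptographic assumptions, no polynomial-time algorithm achieves a subpolynomial factor. On the other hand, finding an $O(\log n)$-approximate pure Nash equilibrium is in PPAD∩PLS. Thus our hardness result cannot be strengthened to PLS-hardness unless PLS ⊆ PPAD.

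**Keywords:** network design · cost sharing · approximate equilibria · computational complexity.

## 1 Introduction

Network design games model agents who build a network together without a central planner [2]. Each agent needs a connection between two points, and the agents who use an edge pay for it in equal parts. Consider, for instance, firms that lease transport links to connect their sites. A link that is too expensive for one firm becomes attractive once others use it, and a firm that abandons a link raises the price for those who stay.

These games always have a pure Nash equilibrium, but finding one is PLS-complete [22]. It is therefore natural to ask for less. A firm may be unwilling to change its route unless this cuts its cost by a substantial factor $\alpha$. A state in which no firm can do so is an *$\alpha$-approximate pure Nash equilibrium* ($\alpha$-PNE).

With $k$ players, a $k$-PNE is easy to find: every player takes the path that would be cheapest if she were alone. The known algorithms for general networks improve this only by a constant factor [6]. The known hardness results concern exact equilibria. In this work, we ask whether a constant, logarithmic, or even subpolynomial factor can be achieved in polynomial time.

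### 1.1 Our Results

Let $n$ be the number of players plus the number of edges. We first show that finding an $O(\log n)$-PNE is in PPAD∩PLS (Theorem 1). This distinguishes fair cost sharing from general congestion games, where approximate equilibria are PLS-complete for every polynomial-time computable factor [21]. It also shows that evidence of intractability must come from a class smaller than PLS, unless PLS ⊆ PPAD.

Our main result provides this evidence. For some constant $\delta>0$, finding an $n^\delta$-PNE is UEOPL-hard under polynomial-time reductions, even in acyclic networks (Theorem 2). Unless every problem in UEOPL has a polynomial-time algorithm, the best achievable factor is therefore $n^{\Theta(1)}$.

The difficulty is that sharing changes a price by a factor of at most $n$. A player whose costs are small has no direct influence on a player whose costs are exponentially larger, yet a reduction must pass information between such players. We build a gadget, called a *tester*, that amplifies a signal by a polynomial factor, provided that the signal describes a solution of a given system of equations. A chain of testers gives exponential amplification.

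The rest of the paper is organized as follows. Section 2 introduces the model and states the membership result. Section 3 constructs the testers, and Section 4 proves hardness. Proofs omitted from these sections appear in full in the appendix.

### 1.2 Related Work

Fair cost sharing in networks was introduced by Anshelevich et al. [2]. Syrgkanis [22] proved that exact pure equilibria are PLS-complete in directed networks. Bilò et al. [6] extended this to undirected networks, and gave an algorithm that runs in polynomial time for $\alpha=\Omega(k)$. Better factors are known for special cases, such as rings [6] and metric facility location [16]. Giannakopoulos [15] pointed out the lack of positive results for approximate equilibria of cost-sharing games, and obtained one for randomly perturbed costs.

For congestion games with increasing costs, Skopalik and Vöcking [21] proved inapproximability. Caragiannis et al. [9] gave constant-factor algorithms for polynomial latencies of constant degree. The reduction of [21] uses very steep cost functions, which fair sharing does not provide. Mixed equilibria of congestion games are (PPAD∩PLS)-complete [3], also in networks with linear latencies [1].

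The class UEOPL was introduced by Fearnley et al. [14]. It is contained in PPAD∩PLS and contains the P-matrix linear complementarity problem. It has no polynomial-time algorithm under various cryptographic assumptions, such as the hardness of learning with errors together with iterated squaring [7]; see [4] for an overview. In the black-box model, PLS is not contained in PPAD [8].

Our proofs use several known ideas:

- Simulating a circuit by players with decreasing costs follows [21], and outside options proportional to $1/i$ come from the price-of-stability example in [2].
- Representing labels by shared edges is due to Dodis and Khanna [12].
- Forcing unique routes by convexity goes back to Behrend [5] and Hesse [17].
- We use fingerprints [18], the two-source extractor of Chor and Goldreich [10], and derandomized rounding [19].
- Our counter resembles the halving of a line in [14], and our two output thresholds play the role of the purify gate of [11].

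## 2 Model, Approximate Equilibria, and Membership in PPAD∩PLS

A game consists of a directed graph with rational edge costs $c_e\ge0$ and a set of players. Each player $i$ has a source and a sink, and chooses a path $P_i$ between them. Let $n_e$ be the number of players whose paths contain $e$. The cost of player $i$ is
$$\mathrm{cost}_i(P)=\sum_{e\in P_i}c_e/n_e .$$

**Definition 1 ($\alpha$-PNE).** A profile $P$ is an *$\alpha$-PNE* if $\mathrm{cost}_i(P)\le\alpha\cdot\mathrm{cost}_i(P_i',P_{-i})$ for every player $i$ and every path $P_i'$ available to her.

Write $H_j=1+1/2+\dots+1/j$. The function $\sum_e c_eH_{n_e}$ is an exact potential [20], so an $\alpha$-PNE exists for every $\alpha\ge1$.

**Theorem 1.** *Finding a $40(\lceil\log_2 n\rceil+2)$-PNE is in* PPAD∩PLS.

The proof computes a stationary point of a fractional game in which every edge has $\Theta(\log n)$ additional fictitious users, and rounds it. The fictitious users absorb the rounding error.

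## 3 Gates and Testers: Computation in an Approximate Equilibrium

Throughout this section, $N$ is a sufficiently large integer, $\alpha\ge N^2$ is a prime, and $\mathbb F=\mathbb F_\alpha$. Every player has her own source and sink. A *link* is an edge of cost zero. All other edges that we name are vertex-disjoint, and linking $e$ to $e'$ means adding a link from the head of $e$ to the tail of $e'$.

### 3.1 Gates

A *node* $u$ has a finite set of values and at least $10\alpha^2$ players. For each value $z$ it has a *track* $T(u,z)$, which is a sequence of edges with each linked to the next. All tracks of $u$ have the same total cost $C_u$. In a given profile, $u$ *has value $z$* if all its players traverse $T(u,z)$. A node may have no value. It is *Boolean* if its set of values is $\{0,1\}$.

A *gate* $h$ is a node with $M$ players $h_1,\dots,h_M$ that *reads* some input nodes. The number $M$ is fixed in Section 3.3 and satisfies $M\ge10\alpha^2$ and $H_M\le\alpha/5$.

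For each input $u$, every track of $u$ contains a *block* of $M$ consecutive edges reserved for $h$, one for each player. The edge of $h_i$, her *cell*, costs $5\alpha^2C_h/i$. The tracks of a node that is read consist of these blocks, so
$$C_u=5\alpha^2H_M\sum_{h\text{ reads }u}C_h\le\alpha^3\sum_{h\text{ reads }u}C_h. \tag{1}$$
If no gate reads $u$, each track is a single edge whose cost we specify separately.

Player $h_i$ also has a private *default edge* of cost $3\alpha C_h/i$, linked from her source. There are two kinds of gates.

**Selectors.** The inputs are Boolean, and each input $u$ is tagged with a value $z_u\ne0$ of $h$. The cells of each block are in the order $1,\dots,M$. We add the following links:

- from each default edge to the start of $T(h,0)$;
- from the source of $h_i$ to her cell on $T(u,0)$, for each input $u$;
- from every cell of $h$ on $T(u,0)$ to the start of $T(h,z_u)$;
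- from the end of every track of $h$ to the sinks of its players.

A *NAND gate* is a Boolean selector. A *NOT gate* is a NAND gate with one input.

**Joins.** There is a first input $u$ and a second input $u'$, and the values of $h$ are the pairs $(z,z')$ of their values. The cells are in the order $1,\dots,M$ on $u$, and $M,\dots,1$ on $u'$. We add the following links:

- from the default edge of $h_i$ to her sink;
- from the source of $h_i$ to her cell on each track of $u$;
- from every cell of $h$ on $T(u,z)$ to the start of each $T(h,(z,z'))$;
- from the end of $T(h,(z,z'))$ to every cell of $h$ on $T(u',z')$;
- from the cell of $h_i$ on each track of $u'$ to her sink.

There are two kinds of *intended route* for $h_i$. The first uses her default edge, followed by $T(h,0)$ if $h$ is a selector. The second starts at her own cell, possibly continues within that block, and traverses one whole track of $h$. For a join, it then ends with part of the block on the second input.

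Lemma 3 will show that no player has an unintended route. By the order of the cells, the cell of $h_i$ on a track of $u$ can then be used only by the players of $u$ and by $h_1,\dots,h_i$.

**Lemma 1.** *In every $\alpha$-PNE the following hold.*

1. *If all inputs of a selector have value $1$, it has value $0$. If an input $u$ has value $0$ and all inputs with a different tag have value $1$, it has value $z_u$.*
2. *If the inputs of a join have values $z$ and $z'$, it has value $(z,z')$.*

In particular, a circuit of NAND gates computes correctly when all its inputs have values. Moreover, an OR has value $1$ as soon as one input has value $1$, and an AND has value $0$ as soon as one input has value $0$.

### 3.2 The Fingerprint Network

Let $K=2^{11}$ and $R=\mathbb F^K$. For $r\in R$ and $y\in\mathbb F^N$, define the *fingerprint*
$$\mathrm{fp}_r(y)=\Big(\sum_{j=1}^N y_j\,r_\kappa^{\,j}\Big)_{\kappa=1,\dots,K}\in R .$$
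Shorter strings are padded with zeros. For a uniform $r$, two distinct vectors have the same fingerprint with probability at most $(N/\alpha)^K\le\alpha^{-1024}$.

Fix a matrix $A\in\mathbb F^{N\times N}$. Let $\Gamma=R^3$ and $\Omega=R^3\times\Gamma^2$. An element $\omega=(r_0,r_1,r_2,\mu_0,\mu_1)\in\Omega$ consists of three seeds and two masks. The *state* of a bit string $w$ under $\omega$ is
$$\zeta(w)=\big(\mathrm{fp}_{r_0}(w),\ \mathrm{fp}_{r_1}(w),\ \mathrm{fp}_{r_2}(Aw)\big)\in\Gamma .$$
We index its components by $0,1,2$. Appending a bit $b$ in position $\ell$ adds $b\,\zeta(e_\ell)$ to the state, where $e_\ell$ is the $\ell$-th unit vector.

Let $Q=|\Omega|^6$, and fix a surjective $\mathbb F$-linear map $\pi:\mathbb F_Q\to\Omega$. For $v=(v_1,v_2)\in\mathbb F_Q^2$, put $\omega(v)=\pi(v_1v_2)$. Number the elements of $\mathbb F_Q$ by $0,\dots,Q-1$, and write $\bar v_i$ for the number of $v_i$. Define
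$$Z=(\mathbb Z/2NQ^2\mathbb Z)^3,\qquad \varphi(v)=(\bar v_1,\ \bar v_2,\ \bar v_1^2+\bar v_2^2)\in Z .$$

The network has $N$ layers. There is a *label edge* $(\ell,a,r,f,m)$ for every layer $\ell\le N$, position $a\in Z$, seed $r\in R$, fingerprint $f\in R$ and $m\in\Gamma$. Label edges that differ only in $f$ form a *bundle*, so there are $B=N|Z||R||\Gamma|$ bundles. Write
$$E_\ell(a,\omega,\zeta)=(\ell,\ a,\ r_i,\ \zeta_i,\ \zeta+\mu_i),\qquad i=\ell\bmod2 .$$
Thus an edge displays one seed and the corresponding fingerprint, and stores the whole state under a mask. For all $\ell<N$, $a$, $v$, $\zeta$ and $b\in\{0,1\}$, we link
$$E_\ell(a,\omega(v),\zeta)\quad\text{to}\quad E_{\ell+1}\big(a+\varphi(v),\ \omega(v),\ \zeta+b\,\zeta(e_{\ell+1})\big),$$
where $\zeta(e_{\ell+1})$ is computed under $\omega(v)$.

A *group* is a pair $g=(a,v)$ in $\mathcal G=Z\times\mathbb F_Q^2$. Its seeds and states are those of $\omega(v)$.

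- The *path of $w\in\{0,1\}^N$* for $g$ consists of the edges $E_\ell(a+\ell\varphi(v),\omega(v),\zeta(w_{\le\ell}))$, for $\ell=1,\dots,N$.
- The *entries* of $g$ are the first edges of these paths.
- The *exits* of $g$ are the edges $E_N(a+N\varphi(v),\omega(v),\zeta)$, for $\zeta\in\Gamma$. The *checksum* of such an exit is $\zeta_2$.

A *solution* of $Aw=d$ always means a solution in $\{0,1\}^N$. For a fixed $w$, the paths of $w$ for all groups together use at most one edge per bundle. The next lemma says that even $2L$ edges per bundle, where $L=\alpha^{74}$, allow few groups to pass off a non-solution.

**Lemma 2.**

1. *Every path in the fingerprint network from an entry of $g$ to an exit of $g$ is the path of some string for $g$.*
2. *Let $d\in\mathbb F^N$, and let $S$ be a set of at most $2LB$ label edges. Call $g$ **fooled** if some $w\in\{0,1\}^N$ with $Aw\ne d$ has its path for $g$ inside $S$, with checksum $\mathrm{fp}_{r_2}(d)$. Then fewer than $\alpha^{-15}|\mathcal G|$ groups are fooled.*

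*Proof sketch.* Call a prefix popular at a position if its fingerprints often appear in $S$ there. Few prefixes are popular. Consecutive layers display independent seeds, so a popular prefix is unlikely to pass one layer and then have an unpopular extension pass the next. Hence almost every group is confined to a short list of strings that does not depend on its seeds, and the checksum rejects the non-solutions on that list.

### 3.3 Testers

Let $\mathcal L$ consist of the linear forms $w\mapsto w_i$ and $w\mapsto\sum_{j\le\ell}w_j\rho^j$, for $i,\ell\le N$ and $\rho\in\mathbb F$. Then $|\mathcal L\times\mathbb F|\le\alpha^3$. Set $M=\alpha^{35}|\mathcal G|$. Since $M=\alpha^{O(1)}$, we have $H_M\le\alpha/5$.

A *tester* has a matrix $A$, a *scale* $\beta>0$, and its own copy of the fingerprint network. Its *input* is a family of Boolean nodes $I(\lambda,z)$, for $\lambda\in\mathcal L$ and $z\in\mathbb F$. The input *encodes $w$* if $I(\lambda,z)$ has value $1$ when $\lambda(w)=z$, and value $0$ otherwise. Put $\sigma=\beta/|\mathcal G|$. The tester has four parts.

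**Labels.** Every label edge costs $c=\alpha^{16}\beta/(LB)$. Each bundle $(\ell,a,r,m)$ is the set of tracks of a gate with value set $R$. This gate is the root of its own complete binary tree of joins with $K$ leaves.

Leaf $\kappa$ is a selector with value set $\mathbb F$, associated with the form $\lambda(w)=\sum_{j\le\ell}w_jr_\kappa^j$. For each $z\ne0$, it reads a new NOT gate with tag $z$, and this NOT gate reads $I(\lambda,z)$. By Lemma 1, if the input encodes $w$, the root has value $\mathrm{fp}_r(w_{\le\ell})$.

**Permits.** For every group $g$ and $f\in R$ there is a NOT gate, the *permit* $(g,f)$, with track cost $\alpha^{17}\beta$. It reads a new NOT gate that nothing else reads. The exits of $g$ with checksum $f$ are linked to track $1$ of this permit. The permits are *correct for $d$* if permit $(g,f)$ has value $1$ when $f=\mathrm{fp}_{r_2}(d)$, and value $0$ otherwise. Here $r_2$ is the seed of $g$.

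**Verifiers.** Each group $g$ has $\alpha^{15}$ players, called *verifiers*, and one *sensor* edge of cost $\sigma$. Their sources are linked to this sensor and to the entries of $g$. The sensor and track $1$ of every permit of $g$ are linked to their sinks.

A verifier is *idle* if she uses only her sensor. She is *active* if she uses the path of a string and then a permit. For each active verifier we fix one string whose path she uses, and call it *her string*. It can be read from the profile in polynomial time.

**Taps.** The sensors are linked, in an arbitrary order, into one *chain*. There are two Boolean nodes, the *taps* $\mathrm{hi}$ and $\mathrm{lo}$, with $10\alpha^2$ players each. A tap player can traverse the whole chain and then track $0$ of her tap. Alternatively, she can take a private edge and then track $1$. Both tracks are linked to her sink. The private edge costs $\beta/\alpha^5$ for $\mathrm{hi}$ and $\beta/\alpha^{12}$ for $\mathrm{lo}$.

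We connect testers by additional NAND gates, which read taps or one another. Each input node, and each node read by the NOT gate preceding a permit, is a tap or one of these additional gates.

**Lemma 3.** *A network assembled in this way is acyclic, and every source–sink path of every player is one of the routes described for her above.*

**Lemma 4.** *Suppose that both taps of a tester have track cost at most $\beta/\alpha^{14}$. In every $\alpha$-PNE:*

1. *Either $\mathrm{hi}$ has value $0$ or $\mathrm{lo}$ has value $1$.*
2. *If the permits are correct for $d$ and the input encodes a solution of $Aw=d$, both taps have value $1$.*
3. *If the permits are correct for $d$ and no active verifier's string solves $Aw=d$, both taps have value $0$.*

Part 3 makes no assumption on the input nodes. The amplification comes from the cost of the labels. The input has to pay for only one edge per bundle, at a total cost of $\beta/\alpha^{58}$, whereas a tap supports tracks of cost $\beta/\alpha^{14}$.

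## 4 Directed Networks: UEOPL-Hardness

**Theorem 2.** *There is a constant $\delta>0$ such that finding an $n^\delta$-PNE is* UEOPL*-hard under polynomial-time reductions, even in acyclic networks.*

Before giving the proof, we recall the problem that defines the class.

**Definition 2 (Unique End of Potential Line [14]).** We are given circuits $\mathsf S,\mathsf P$ mapping bit strings of a fixed length to strings of the same length, and a circuit $\mathsf V$ with values in $\{0,\dots,2^\nu-1\}$. They satisfy $\mathsf P(\mathbf 0)=\mathbf 0\ne\mathsf S(\mathbf 0)$ and $\mathsf V(\mathbf 0)=0$. The task is to find one of the following:

- (U1) $x$ with $\mathsf P(\mathsf S(x))\ne x$;
- (UV1) $x\ne\mathsf S(x)$ with $\mathsf P(\mathsf S(x))=x$ and $\mathsf V(\mathsf S(x))\le\mathsf V(x)$;
- (UV2) $x\ne\mathbf 0$ with $\mathsf S(\mathsf P(x))\ne x$;
- (UV3) $x\ne x'$, neither fixed by $\mathsf S$, with $\mathsf V(x)=\mathsf V(x')$ or $\mathsf V(x)<\mathsf V(x')<\mathsf V(\mathsf S(x))$.

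Say that $x$ is *valid at time $t$* if $\mathsf V(x)\le t<\mathsf V(\mathsf S(x))$. Nothing is valid at time $2^\nu-1$. We may assume that $\mathbf 0$ is valid at time $0$, since otherwise it is an answer of type U1 or UV1. Let $\mathrm{next}(t,x)$ be $x$ if $t+1<\mathsf V(\mathsf S(x))$, and $\mathsf S(x)$ otherwise.

**Lemma 5.** *An answer can be computed in polynomial time from either of the following:*

1. *two distinct strings that are valid at the same time;*
2. *a string $x$, valid at time $t$, such that $\mathrm{next}(t,x)$ is not valid at time $t+1$.*

*Proof of Theorem 2.* We build a binary counter for the time $t$. An equilibrium will turn out to be a state in which the counter cannot be incremented.

**Equations.** Take a circuit of two-input NAND gates that tests whether $x$ is valid at time $t$. Introduce a variable for each input bit, and an output variable and a slack variable for each gate. A gate with inputs $w_a,w_b$, output $w_c$ and slack $w_{c'}$ gives the equation
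$$w_a+w_b+2w_c=2+w_{c'} .$$
On bits, this forces the correct output and determines the slack, also modulo any prime larger than $4$. Add equations that set the output to $1$ and the time to $t$.

Call the resulting system $\Sigma(t)$. Its solutions are in bijection with the strings valid at time $t$, and only its right-hand side depends on $t$.

After padding the circuit, the number $N$ of variables is sufficiently large and exceeds the size of the instance. There are fewer than $N$ equations, so we can add one more and pad with zero rows to get an $N\times N$ matrix. Choose a prime $\alpha\in[N^2,2N^2]$.

**Levels and stages.** There are $\nu$ *levels*. Level $j$ has *stages* $1,\dots,\tau_j$, where the numbers $\tau_1>\dots>\tau_\nu>1$ are chosen in Lemma 6 below. It also has a Boolean node $y_j$. Given values of $y_1,\dots,y_{j-1}$, let $t_j$ be the time with binary expansion
$$y_1\cdots y_{j-1}\,1\,0\cdots0 .$$

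For every $(\lambda,z)\in\mathcal L\times\mathbb F$, stage $s$ contains a tester of scale $\alpha^s$ for the system $\Sigma(t_j)$ together with the equation $\lambda(w)=z$. Its permits are computed by NAND circuits from $y_1,\dots,y_{j-1}$. For $s\ge2$, its input node $I(\lambda',z')$ is the tap $\mathrm{lo}$ of the tester for $(\lambda',z')$ in stage $s-1$ of the same level.

**Counter.** Let $\mathrm{hi}^j_{i,b}$ and $\mathrm{lo}^j_{i,b}$ be the taps of the tester for $w_i=b$ in the last stage of level $j$. Define
$$y_j=\bigwedge_{i=1}^N\big(\mathrm{hi}^j_{i,0}\vee\mathrm{hi}^j_{i,1}\big).$$

A *controller* circuit reads only the nodes $y_j$ and $y_j\wedge\mathrm{lo}^j_{i,1}$. It computes the following:

- the time $t$ with binary expansion $y_1\cdots y_\nu$;
- the string $x$ contained in the assignment $(y_j\wedge\mathrm{lo}^j_{i,1})_{i\le N}$ of the last level $j$ with $y_j=1$, or $x=\mathbf 0$ if there is no such level;
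- the assignment $w^*\in\{0,1\}^N$ obtained by evaluating the validity circuit on $(t+1,\mathrm{next}(t,x))$.

The *supply* of level $j$ consists of the $N$ nodes
$$\mathrm{sup}^j_i=\mathrm{lo}^j_{i,1}\vee\big(w^*_i\wedge\neg\,\mathrm{lo}^j_{i,0}\big). \tag{2}$$
Further NAND circuits read the supply and compute its encoding, which is the input of every tester in stage $1$ of level $j$.

All gates have fan-in at most $\alpha$. We delete gates that do not lead to a label or a permit, and give unread taps track cost $0$. Equation (1) then determines all remaining costs.

**Lemma 6.** *The numbers $\tau_j$ can be chosen so that every tap in stage $s$ has track cost at most $\alpha^{s-14}$, and the game can be constructed in time $\alpha^{O(1)}$.*

In particular, $n\le\alpha^{1/\delta}$ for an absolute constant $\delta>0$. Every $n^\delta$-PNE is therefore an $\alpha$-PNE, and Lemma 4 applies to every tester.

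**Analysis of one level.** Fix an $\alpha$-PNE. Suppose that $y_1,\dots,y_{j-1}$ have values, so that the permits of level $j$ are correct. Let $X_j$ be the set of strings of active verifiers in level $j$ that solve the system of their own tester. All members of $X_j$ solve $\Sigma(t_j)$, and $X_j$ is computable in polynomial time.

If $|X_j|\ge2$, Lemma 5(1) gives an answer. So assume $|X_j|\le1$.

*Claim A.* Let $w$ solve $\Sigma(t_j)$, and suppose $X_j\subseteq\{w\}$. In every stage of level $j$, the taps for $(\lambda,z)$ with $z\ne\lambda(w)$ have value $0$. If the supply has value $w$, then $y_j$ has value $1$.

The first statement is Lemma 4(3). For the second, the input of stage $1$ encodes $w$. Whenever the input of a stage encodes $w$, Lemma 4(2) gives value $1$ to its taps with $z=\lambda(w)$. Together with the first statement, this shows that the input of the next stage encodes $w$. By induction, $\mathrm{hi}^j_{i,w_i}$ has value $1$ for every $i$. Hence $y_j$ has value $1$.

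*Claim B.* The node $y_j$ has a value. If this value is $1$, the nodes $\mathrm{lo}^j_{i,1}$, for $i\le N$, have values that form a solution of $\Sigma(t_j)$.

If both $\mathrm{hi}^j_{i,0}$ and $\mathrm{hi}^j_{i,1}$ have value $0$ for some $i$, then $y_j$ has value $0$. Otherwise, for each $i$, some tap $\mathrm{hi}^j_{i,b}$ does not have value $0$. By Lemma 4(3), $X_j$ is a singleton $\{w\}$ and $b=w_i$.

By Lemma 4(1), $\mathrm{lo}^j_{i,w_i}$ has value $1$. By Claim A, $\mathrm{lo}^j_{i,1-w_i}$ has value $0$. Hence (2) has value $w_i$, whether or not $w_i^*$ has a value. Claim A now shows that $y_j$ has value $1$.

**Finding an answer.** Apply this analysis to $j=1,\dots,\nu$ in turn. Either we obtain an answer, or all the nodes $y_j$ have values. In the second case, Claim B shows that all inputs of the controller have values.

If $j$ is the last level with $y_j=1$, then $t_j=t$. Thus the controller's string $x$ is valid at time $t$, and this also holds if there is no such level. In particular, $t<2^\nu-1$. If $\mathrm{next}(t,x)$ is not valid at time $t+1$, Lemma 5(2) gives an answer.

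Otherwise, let $j$ be the last level with $y_j=0$. Then $t_j=t+1$, and $w^*$ solves $\Sigma(t_j)$.

Suppose that $X_j\subseteq\{w^*\}$. By Claim A, $\mathrm{lo}^j_{i,1-w_i^*}$ has value $0$ for all $i$. By (2), the supply has value $w^*$, and Claim A gives $y_j=1$. This is a contradiction. Hence $X_j$ contains a solution of $\Sigma(t_j)$ other than $w^*$, and Lemma 5(1) gives an answer. ∎

Together, the two theorems give the following picture.

**Corollary 1.** *Let $\alpha(n)$ be a polynomial-time computable function, at least $1$, with $40(\lceil\log_2 n\rceil+2)\le\alpha(n)\le n^\delta$ for all large $n$. Then finding an $\alpha(n)$-PNE is* UEOPL*-hard and belongs to* PPAD∩PLS*. It is not* PLS*-hard unless* PLS ⊆ PPAD.

## 5 Conclusion and Future Work

We showed that pure equilibria of directed network design games are hard to approximate within a polynomial factor, while a logarithmic factor already places the problem in PPAD∩PLS. The exponent $\delta$ given by our proof is very small, and we have not tried to optimize it.

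We also do not determine where the problem lies between UEOPL and PPAD∩PLS. Our chain of testers relies on the uniqueness of the valid string at each time, so a completeness result seems to need a different amplifier. Finally, the reduction uses directed edges and many source–sink pairs. It does not cover undirected or single-source networks.

## References

1. Anagnostides, I., Panageas, I., Yan, J.: The complexity of Nash equilibrium in network congestion and coordination games. arXiv:2609.33225 (2026)
2. Anshelevich, E., Dasgupta, A., Kleinberg, J., Tardos, É., Wexler, T., Roughgarden, T.: The price of stability for network design with fair cost allocation. SIAM J. Comput. (2008)
3. Babichenko, Y., Rubinstein, A.: Settling the complexity of Nash equilibrium in congestion games. STOC (2021)
4. Batziou, E., Fearnley, J., Hollender, A., Savani, R.: No polynomial-time algorithm for Tarski fixed points unless cryptographic assumptions fail. arXiv:2611.27977 (2026)
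5. Behrend, F.A.: On sets of integers which contain no three terms in arithmetical progression. Proc. Natl. Acad. Sci. (1946)
6. Bilò, V., Flammini, M., Monaco, G., Moscardelli, L.: Computing approximate Nash equilibria in network congestion games with polynomially decreasing cost functions. Distributed Computing (2021)
7. Bitansky, N., Choudhuri, A.R., Holmgren, J., Kamath, C., Lombardi, A., Paneth, O., Rothblum, R.D.: PPAD is as hard as LWE and iterated squaring. TCC (2022)
8. Buresh-Oppenheim, J., Morioka, T.: Relativized NP search problems and propositional proof systems. CCC (2004)
9. Caragiannis, I., Fanelli, A., Gravin, N., Skopalik, A.: Efficient computation of approximate pure Nash equilibria in congestion games. FOCS (2011)
10. Chor, B., Goldreich, O.: Unbiased bits from sources of weak randomness and probabilistic communication complexity. SIAM J. Comput. (1988)
11. Deligkas, A., Fearnley, J., Hollender, A., Melissourgos, T.: Pure-Circuit: Strong inapproximability for PPAD. FOCS (2022)
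12. Dodis, Y., Khanna, S.: Design networks with bounded pairwise distance. STOC (1999)
13. Fearnley, J., Goldberg, P.W., Hollender, A., Savani, R.: The complexity of gradient descent: CLS = PPAD ∩ PLS. J. ACM (2023)
14. Fearnley, J., Gordon, S., Mehta, R., Savani, R.: Unique end of potential line. J. Comput. Syst. Sci. (2020)
15. Giannakopoulos, Y.: A smoothed FPTAS for equilibria in congestion games. arXiv:2306.10600 (2023)
16. Hansen, T.D., Telelis, O.A.: Improved bounds for facility location games with fair cost allocation. COCOA (2009)
17. Hesse, W.: Directed graphs requiring large numbers of shortcuts. SODA (2003)
18. Karp, R.M., Rabin, M.O.: Efficient randomized pattern-matching algorithms. IBM J. Res. Dev. (1987)
19. Raghavan, P.: Probabilistic construction of deterministic algorithms: Approximating packing integer programs. J. Comput. Syst. Sci. (1988)
20. Rosenthal, R.W.: A class of games possessing pure-strategy Nash equilibria. Int. J. Game Theory (1973)
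21. Skopalik, A., Vöcking, B.: Inapproximability of pure Nash equilibria. STOC (2008)
22. Syrgkanis, V.: The complexity of equilibria in cost sharing games. WINE (2010)

## A Omitted Proofs

### A.1 From Section 2

*Proof of Theorem 1.* We use the following result [13]. Let $D$ be a nonempty bounded polytope, and let $\Phi$ have a Lipschitz gradient with a given constant. Suppose that $\Phi$ and $\nabla\Phi$ are given by arithmetic circuits over $\{+,-,\times,\max,\min\}$ with a bounded number of multiplications on each path. Then finding an $\varepsilon$-KKT point for minimizing $\Phi$ on $D$ is in PPAD∩PLS. Such a point $f$ satisfies
$$\langle\nabla\Phi(f),f'-f\rangle\ge-\varepsilon\|f'-f\|_2\quad\text{for all }f'\in D .$$

**The fractional game.** Scale the costs to integers, and let $b=\lceil\log_2n\rceil+2$. Let $\rho$ be the piecewise-linear function that agrees with $1/(b+z)$ at the integers $z=0,\dots,n$. On this range,
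$$1/(b+z)\le\rho(z)\le2/(b+z).$$

Let $D$ be the product, over the players, of the polytopes of unit source–sink flows with entries in $[0,1]$. Put $\bar n_e=\sum_i f_{i,e}$ and
$$\Phi(f)=\sum_e c_e\int_0^{\bar n_e}\rho(z)\,dz .$$
This is a linear combination of linear functions and squares of functions $\max(0,\bar n_e-j)$, so it has the required form. Take an $\varepsilon$-KKT point with $\varepsilon=1/(n^2(b+n))$.

Call $p_e=c_e\rho(\bar n_e)$ the price of $e$, and let $d_i$ be the least price of a path of player $i$. Replacing her flow by such a path shows that $\sum_ep_ef_{i,e}\le d_i+\varepsilon\sqrt n$.

Decompose her flow into paths and cycles. Every positive price is at least $1/(b+n)$. So a path of price greater than $2d_i$ exceeds $d_i$ by at least $1/(b+n)$, and a cycle of positive price costs at least this much. These paths and cycles therefore have total weight at most $1/n$.

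Move the weight of these paths to a cheapest path, and discard all cycles. We obtain a distribution on paths of price at most $2d_i$. When the players draw their paths independently, the expected load $m_e$ of each edge of positive cost satisfies $|m_e-\bar n_e|\le1$.

**Rounding.** The random load $n_e$ is a sum of independent indicators. Hence $\mathbb E[2^{n_e}]\le4^{m_e}$ and $\mathbb E[2^{-n_e}]\le2^{-m_e/2}$. The quantity
$$\sum_e\left(\frac{2^{n_e}}{\mathbb E[2^{n_e}]}+\frac{2^{-n_e}}{\mathbb E[2^{-n_e}]}\right)$$
has expectation at most $2n$. Its conditional expectations are computable in polynomial time. By fixing the players one at a time, we find a profile in which it is at most $2n\le2^{b-1}$. In this profile, every edge of positive cost satisfies
$$n_e+1\le2(b+\bar n_e),\qquad n_e\ge\bar n_e/2-b .$$

If $n_e\ge1$, then $n_e\ge(b+\bar n_e)/(5b)$. This is immediate for $\bar n_e\le4b$, and follows from $n_e\ge\bar n_e/4$ otherwise. Thus player $i$ pays at most $5b$ times the price of her path, which is at most $10b\,d_i$.

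After any deviation she pays at least $c_e/(n_e+1)\ge p_e/4$ on each edge of her path, and so at least $d_i/4$ in total. The profile is a $40b$-PNE. ∎

### A.2 From Section 3

*Proof of Lemma 1.* Call a track of an input *wrong* if that input has a value and the track belongs to a different value. We show by induction on $i$ that $h_i$ traverses the claimed track of $h$ and uses no wrong track. Put $\gamma=C_h/i$.

By induction, $h_1,\dots,h_{i-1}$ traverse the claimed track, so it would cost $h_i$ at most $\gamma$. Her own cell on the track of an input's value would cost her at most $5\alpha^2\gamma/(10\alpha^2)=\gamma/2$.

If she uses a wrong track, her route contains her own cell on it. No player of the input is there, and by induction none of $h_1,\dots,h_{i-1}$ is there. She therefore pays at least $5\alpha^2\gamma$.

Suppose first that $h$ is a selector whose inputs all have value $1$. The default route costs her at most $3\alpha\gamma+\gamma\le4\alpha\gamma$. Every other route uses a wrong track and costs more than $\alpha$ times this. So she takes the default route.

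In the remaining cases, she has a route through the claimed track of cost at most $2\gamma$. This excludes the default route, which costs at least $3\alpha\gamma$. It also excludes all routes that use a wrong track. Every remaining route traverses the claimed track. ∎

*Proof of Lemma 2.* **Part 1.** Let $g=(a,v)$, and suppose that the links of the path are generated by $v^{(1)},\dots,v^{(N-1)}$. The positions of the entry and the exit give
$$\sum_j\varphi(v^{(j)})=(N-1)\varphi(v)\quad\text{in }Z .$$
All coordinates of both sides, computed over the integers, lie in $[0,2NQ^2)$. So the equality holds over the integers. It implies $\sum_j\|\bar v^{(j)}-\bar v\|_2^2=0$, and hence every link is generated by $v$.

Given $v$, an edge $E_\ell(a',\omega(v),\zeta)$ determines $\zeta$. Each link therefore appends one bit to the current string, as required.

**Part 2.** We compare two distributions of a triple $(a,a',\omega)$. In both, $a$ and $v$ are independent and uniform, and $a'=a+\varphi(v)$. In the *real* distribution, $\omega=\omega(v)$. In the *ideal* distribution, $\omega$ is uniform and independent of $a$ and $v$.

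*Comparison.* Let $F_y,G_y$ be finitely many real functions on $Z\times\Omega$, with $\sum_yF_y^2\le|\Omega|$ and $\sum_yG_y^2\le|\Omega|$ everywhere. We claim that
$$\Big|(\mathbb E_{\rm real}-\mathbb E_{\rm ideal})\sum_yF_y(a,\omega)\,G_y(a',\omega)\Big|\le\frac1{|\Omega|}. \tag{3}$$

Fix $\omega$, and put $D(v)=\mathbf 1[\omega(v)=\omega]-1/|\Omega|$. Expand $D$ in the nontrivial characters of $\Omega$. Since $\pi$ is linear and surjective, this writes $D$ as a combination of functions $\psi(v_1v_2)$, where $\psi$ is a nontrivial additive character of $\mathbb F_Q$. The coefficients have total absolute value less than $1$.

For a character $\chi$ of $Z$, the function $\chi(\varphi(v))$ is a product of a function of $v_1$ and a function of $v_2$, both of modulus $1$. The matrix $(\psi(v_1v_2))_{v_1,v_2}$ has orthogonal rows, so its operator norm is $\sqrt Q$. It follows that
$$\big|\mathbb E_v\,D(v)\chi(\varphi(v))\big|\le Q^{-1/2}\quad\text{for every }\chi .$$
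Fourier expansion on $Z$ and Parseval's identity now give
$$\big|\mathbb E_{a,v}\,D(v)F_y(a,\omega)G_y(a+\varphi(v),\omega)\big|\le Q^{-1/2}\,\|F_y(\cdot,\omega)\|_2\,\|G_y(\cdot,\omega)\|_2 ,$$
where the norms use the uniform measure on $Z$. Sum over $y$ by Cauchy–Schwarz, and then over $\omega$. The result is at most $|\Omega|^2Q^{-1/2}=1/|\Omega|$, which proves (3).

*Heavy positions.* Set $\Lambda=\alpha^{16}L=\alpha^{90}$ and $W=2\Lambda^3$. Call $(\ell,a)$ *heavy* if $S$ has more than $\Lambda|R||\Gamma|$ edges in layer $\ell$ at position $a$. There are at most $2N\alpha^{-16}|Z|$ heavy pairs.

The position of a random group in any fixed layer is uniform. So at most a $2N\alpha^{-16}$ fraction of the groups meet a heavy pair. We set these groups aside and remove all edges at heavy pairs from $S$.

*Popular prefixes.* For $w\in\{0,1\}^\ell$, let
$$\mathrm{pop}_{\ell,a}(w)=\Pr_{r\in R,\ m\in\Gamma}\big[(\ell,a,r,\mathrm{fp}_r(w),m)\in S\big].$$
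Let $\mathcal P_\ell(a)$ be the set of strings with $\mathrm{pop}_{\ell,a}(w)\ge\Lambda^{-2}$.

The edge sets counted for two distinct strings share at most $\alpha^{-1024}|R||\Gamma|$ edges. By inclusion–exclusion, any set of at most $W$ strings has total popularity at most $\Lambda+W^2\alpha^{-1024}<2\Lambda$. Since $W\Lambda^{-2}=2\Lambda$, we obtain
$$|\mathcal P_\ell(a)|<W,\qquad\sum_{w\in\mathcal P_\ell(a)}\mathrm{pop}_{\ell,a}(w)\le2\Lambda. \tag{4}$$

Say that $w\in\{0,1\}^\ell$ *passes at $(a,\omega)$* if $E_\ell(a,\omega,\zeta(w))\in S$. For $\ell=0$, the empty string always passes, has popularity $1$, and belongs to $\mathcal P_0(a)$.

*One layer.* Fix $\ell\ge1$. Let $U_\ell(a,a',\omega)$ count the strings $y=wb\in\{0,1\}^\ell$ such that

- $w\in\mathcal P_{\ell-1}(a)$ and $w$ passes at $(a,\omega)$;
- $y\notin\mathcal P_\ell(a')$ and $y$ passes at $(a',\omega)$.

Layers $\ell-1$ and $\ell$ use different seeds and different masks. In the ideal distribution, for fixed $a,a',w,b$, their displayed seeds and masked states are therefore independent and uniform. By (4),
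$$\mathbb E_{\rm ideal}\,U_\ell\le2\Lambda\cdot2\cdot\Lambda^{-2}=4/\Lambda .$$

To apply (3), let $F_y(a,\omega)$ be the indicator of the first condition. Then $\sum_yF_y\le2W$. Let $G_y(a',\omega)$ indicate that $y\in\mathcal P_\ell(a')$ and $y$ passes at $(a',\omega)$. Then $\sum_yG_y\le W$. We have
$$U_\ell=\sum_{\zeta\in\Gamma}\Big(\sum_{y:\ \zeta(y)=\zeta}F_y(a,\omega)\Big)\mathbf 1\big[E_\ell(a',\omega,\zeta)\in S\big]\;-\;\sum_yF_y(a,\omega)\,G_y(a',\omega).$$
Both sums have the form required in (3), because $4W^2\le|\Omega|$ and $|\Gamma|\le|\Omega|$. Hence
$$\mathbb E_{\rm real}\,U_\ell\le4/\Lambda+2/|\Omega| .$$
For a random group, its positions in layers $\ell-1$ and $\ell$, together with $\omega(v)$, have the real distribution.

*The checksum.* Let $U(a,\omega)$ count the strings $w\in\mathcal P_N(a)$ with $Aw\ne d$ and $\mathrm{fp}_{r_2}(Aw)=\mathrm{fp}_{r_2}(d)$. Its ideal expectation is at most $W\alpha^{-1024}$. By (3), with $F=U$ and $G=1$, its real expectation is larger by at most $1/|\Omega|$.

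Consider a group that was not set aside, and for which all the counts $U_\ell$ and $U$ vanish at its positions. By induction on $\ell$, every string whose path lies in $S$ has all its prefixes popular. Since $U$ vanishes, the group is not fooled. The fraction of fooled groups is therefore at most
$$2N\alpha^{-16}+N\Big(\frac4\Lambda+\frac2{|\Omega|}\Big)+W\alpha^{-1024}+\frac1{|\Omega|}<3N\alpha^{-16}<\alpha^{-15}. \qquad∎$$

*Proof of Lemma 3.* Sources have no incoming edges and sinks have no outgoing edges. Apart from links at sources, sinks and private edges, and links within a track or a chain, there are four types of links:

1. from the end of a chain to track $0$ of its taps;
2. from track $0$ of a Boolean node to the tracks of the selectors that read it;
3. from the first input of a join to the join, and from the join to its second input;
4. from one layer of label edges to the next, and from the last layer to track $1$ of permits.

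Track $0$ of a NAND gate is entered only from sources and their private edges. Track $1$ of a Boolean node leads only to sinks. Leaves and permits read only NOT gates that have no other reader. Consequently, no path leads from a chain to a tree of joins or to a permit. This determines the routes of the tap players, and of verifiers who start at a sensor.

A player of a NAND gate who leaves an input track through another gate's block reaches track $1$ of another NAND gate. From there she cannot reach her own sink. So she must leave through her own block, and her route is intended.

Now contract each node of a tree of joins to a point. The links of type 3 orient the edges of this tree. A path can leave the tree only through its root, towards a later layer or a permit, and it can never return.

A path from the first input of a join to its second input must therefore use the two tree edges between them. It enters the track of the join at its start and leaves at its end. Similarly, a player of a leaf enters a track of that leaf at its start. She cannot leave it early and still reach her sink.

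Finally, a verifier who moves from a label edge down into its tree cannot reach her sink. So a verifier who starts at an entry stays on label edges until she reaches an exit of her group and its permit. By Lemma 2(1), she is active.

The same description of the links shows that there are no directed cycles. ∎

*Proof of Lemma 4.* Let $i_g$ be the number of idle verifiers in group $g$, and put
$$\Theta=\sum_g\frac{\sigma}{i_g+1}.$$
There are $20\alpha^2\le\alpha^3$ tap players. Hence the cost of the chain to a tap player, currently or after a deviation, lies between $\Theta/\alpha^3$ and $\Theta$.

Consider a tap whose private edges cost $D$. Its track cost is at most $D/\alpha^2$.

- If $\Theta\le D/\alpha^2$, the route through the chain costs at most $2D/\alpha^2<D/\alpha$. So the tap has value $0$.
- If $\Theta\ge\alpha^5D$, that route costs at least $\alpha^2D>\alpha(D+D/\alpha^2)$. So the tap has value $1$.

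This gives the following conditions.

| Tap | Has value $0$ if | Has value $1$ if |
|---|---|---|
| $\mathrm{hi}$ | $\Theta\le\beta/\alpha^7$ | $\Theta\ge\beta$ |
| $\mathrm{lo}$ | $\Theta\le\beta/\alpha^{14}$ | $\Theta\ge\beta/\alpha^7$ |

Part 1 follows by comparing $\Theta$ with $\beta/\alpha^7$.

**Part 2.** Suppose that the input encodes a solution $w$. For every group, each label edge on the path of $w$ carries the $M$ players of its bundle. Track $1$ of the permit for its checksum also carries $M$ players. This route would cost a verifier at most
$$\frac{Nc+\alpha^{17}\beta}{M}\le\frac{2\sigma}{\alpha^{18}} .$$
An idle verifier pays at least $\sigma/(\alpha^{15}+20\alpha^2)\ge\sigma/\alpha^{16}$, which is more than $\alpha$ times this amount. So no verifier is idle. Hence $\Theta=\beta$, and both taps have value $1$.

**Part 3.** Every verifier pays at most $\alpha\sigma$, since she can become idle at a cost of at most $\sigma$. She therefore cannot use a permit of value $0$, whose track $1$ would cost her at least $\alpha^{17}\beta/\alpha^{15}>\alpha\sigma$. Thus every active verifier has checksum $\mathrm{fp}_{r_2}(d)$.

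Let $S$ be the set of label edges of this tester that are in use. Their total cost $c|S|$ is paid by the verifiers and by the players of the bundles.

- The verifiers pay at most $\alpha^{15}|\mathcal G|\cdot\alpha\sigma=\alpha^{16}\beta=LBc$ in total.
- Player $i$ of a bundle has a default route of cost $3\alpha c/i$. So the players of one bundle pay at most $3\alpha^2H_Mc\le\alpha^3c$.

It follows that $|S|\le(L+\alpha^3)B\le2LB$.

By assumption, no active verifier's string is a solution. So every group with an active verifier is fooled. By Lemma 2(2), these groups form less than an $\alpha^{-15}$ fraction of all groups. Every other group has $i_g=\alpha^{15}$. Therefore
$$\Theta\le2\beta/\alpha^{15}\le\beta/\alpha^{14},$$
and both taps have value $0$. ∎

### A.3 From Section 4

*Proof of Lemma 5.* A valid string is not fixed by $\mathsf S$. Suppose that $x\ne x'$ are valid at time $t$, with $\mathsf V(x)\le\mathsf V(x')$. Then $\mathsf V(x')\le t<\mathsf V(\mathsf S(x))$, so the pair is an answer of type UV3.

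In the second case, $x$ is not valid at time $t+1$, since otherwise $\mathrm{next}(t,x)=x$ would be valid. So $x'=\mathrm{next}(t,x)=\mathsf S(x)$ satisfies $\mathsf V(x')=t+1$. As $x'$ is not valid at that time, $\mathsf V(\mathsf S(x'))\le\mathsf V(x')$.

If $\mathsf S(x')\ne x'$, then $x'$ is an answer of type U1 or UV1. If $\mathsf S(x')=x'$, then $\mathsf P(\mathsf S(x))=\mathsf P(\mathsf S(x'))$ cannot equal both $x$ and $x'$. One of them is then an answer of type U1. ∎

*Proof of Lemma 6.* **Intermediate stages.** Consider a tap in stage $s<\tau_j$. It feeds only the label trees of stage $s+1$ of its level.

A path of gates from the tap to a bundle consists of a NOT gate, a leaf and $11$ joins. There are at most $K\le\alpha$ such paths to each bundle. Stage $s+1$ has at most $\alpha^3$ testers, and in each of them the track costs of the bundles sum to $\alpha^{16}\alpha^{s+1}/L$. By (1), the track cost of the tap is at most
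$$\alpha\cdot\alpha^{3\cdot13}\cdot\alpha^3\cdot\alpha^{s+17}/\alpha^{74}=\alpha^{s-14}.$$

**Last stages.** Let $\Delta$ bound the number of gates on a path from a last-stage tap to a bundle or a permit. The circuits described in the reduction allow $\Delta=N^{O(1)}$. This bound does not depend on the number of stages, because fan-out is unrestricted.

A last-stage tap of level $j$ feeds only permits of levels greater than $j$ and bundles of first stages. There are at most $\alpha^\Delta$ paths from it to each of these. The track costs of all bundles and permits in stage $s$ of one level sum to at most $\alpha^{C+s}$, for an absolute integer constant $C$.

Set $\tau_{\nu+1}=1$ and $\tau_j=\tau_{j+1}+4\Delta+C+16$. Summing over at most $\alpha$ levels and over the stages $s\le\tau_{j+1}$, the track cost of the tap is at most
$$\alpha^{\Delta}\cdot\alpha^{3\Delta}\cdot\alpha^{C+2+\tau_{j+1}}=\alpha^{\tau_j-14}.$$

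**Size.** There are $N^{O(1)}$ stages. The numbers $Q$, $|Z|$, $B$ and $M$ are all $\alpha^{O(1)}$, and the field $\mathbb F_Q$ can be constructed by exhaustive search. Thus the numbers of players and edges are $\alpha^{O(1)}$.

The costs follow from the prescribed costs by (1), along paths of at most $\Delta+13$ gates. They are rational numbers with $\alpha^{O(1)}$ bits. All exponents hidden in this notation are absolute constants. ∎
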